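\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\ii{\mathrm{i}}
\def\cS{\mathcal{S}}
\def\cC{\mathcal{C}}
\def\cX{\mathcal{X}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\rk{\operatorname{rank}}

\title{Joint distributions of the Airy sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compute the joint law of the Airy sheet on grids of size up to $3\times3$ or $2\times5$, as an absolutely convergent series of contour integrals. This determines all two- and three-point distributions of the sheet, including the joint law of two last passage times whose paths run side by side. The formula is the limit of an exact identity for Poisson last passage percolation with any number of sources and targets, which extends the identities of Gessel and of Borodin--Okounkov. To prove it we identify the probability with the Hilbert series of a variety of matrices and resolve the singularities of that variety.
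\end{abstract}

\section{Introduction and main results}

\paragraph{Background and motivation.} Longest paths in a random environment become computable once the Robinson--Schensted--Knuth correspondence turns them into largest parts of random partitions. Betea and Occelli~\cite{BO21}, whose paper is our starting point, take this route on a cylinder: they pass from last passage percolation to a periodic Schur measure, then to a Fredholm determinant, then to an Airy-type limit. The route has a limitation that is already present in the plane. A Schur process records several passage times at once when the paths share an endpoint or are forced to cross. It does not record two paths that run side by side.

In the scaling limit, the passage times between two horizontal lines form the \emph{Airy sheet} $\cS(x,y)$, where $x$ is the source and $y$ the target. Dauvergne, Ortmann and Vir\'ag~\cite{DOV22} constructed it from the Airy line ensemble and built the directed landscape out of it; see~\cite{DS26} for recent related work. Each $\cS(x,y)+(x-y)^2$ has the Tracy--Widom GUE law. Two kinds of joint probabilities are known exactly.
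\begin{itemize}
\item For a fixed source one has the Airy process~\cite{PS02}. Shift invariance~\cite{BGW22,Dau22,Gal21} extends this to pairwise crossing paths.
\item Events $\{\cS(x_i,y_j)\le g_j-f_i\text{ for all }i,j\}$, with additive thresholds, have the transition probabilities of the KPZ fixed point~\cite{MQR21}.
\end{itemize}
Neither gives the law of the pair $(\cS(0,0),\cS(1,1))$. There are finite-size formulas for multi-species particle systems, see e.g.~\cite{GMW23}, but to our knowledge no formula for this law has been found. We give one here.

\paragraph{Main result.} Fix sources $x_1>\dots>x_n$ and targets $y_1<\dots<y_m$. Note the opposite orders. A \emph{cell} is a pair $c=(i,j)$, and we put $\cS_c=\cS(x_i,y_j)$ and $v_c=y_j-x_i$. We write $(i,j)\le(i',j')$ if $i\le i'$ and $j\le j'$. Comparable cells correspond to paths that must meet, and incomparable cells to paths side by side.

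Let $\cC$ be the cone of \emph{submodular} real arrays $s=(s_c)$, those satisfying
\begin{equation}\label{eq:sub}
s_{i,j}+s_{i+1,j+1}\le s_{i+1,j}+s_{i,j+1}\qquad(i<n,\ j<m).
\end{equation}
The quadrangle inequality~\cite{DOV22} says that $(\cS_c)\in\cC$ almost surely.

Given non-negative integers $k=(k_c)$ with sum $|k|$, attach variables $z^c_a,w^c_a$, $1\le a\le k_c$, to each cell and set
\begin{equation}\label{eq:W}
W=\prod_c\det_{1\le a,b\le k_c}\left[\frac1{z^c_a-w^c_b}\right]^2\ \prod_{c<c'}\ \prod_{a=1}^{k_c}\prod_{b=1}^{k_{c'}}\frac{(z^c_a-z^{c'}_b)(w^c_a-w^{c'}_b)}{(z^c_a-w^{c'}_b)(w^c_a-z^{c'}_b)}.
\end{equation}
Our formula is the series
\begin{equation}\label{eq:Phi}
\Phi(s)=\sum_k\frac{(-1)^{|k|}}{\prod_c(k_c!)^2}\int W\ \prod_c\prod_{a=1}^{k_c}\frac{G_c(z^c_a)}{G_c(w^c_a)}\,\frac{dz^c_a\,dw^c_a}{(2\pi\ii)^2},\qquad G_c(u)=e^{u^3/3+v_cu^2-s_cu}.
\end{equation}
The variable $z^c_a$ runs upwards along $-v_c+\delta+\ii\R$, and $w^c_a$ upwards along $-v_c-\delta+\ii\R$. Here $\delta>0$ is any number such that $2\delta<v_{c'}-v_c$ whenever $c<c'$. The term $k=0$ equals $1$.

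\begin{thm}\label{thm:main}
Assume that
\begin{equation}\label{eq:tame}
\frac1{n+1}+\frac1{m+1}\ge\frac12,
\end{equation}
as holds for the grids $3\times3$, $2\times5$ and $5\times2$. Then~\eqref{eq:Phi} converges absolutely and defines an entire function of $s$. Moreover:
\begin{itemize}
\item (i) (submodular thresholds) for every $s\in\cC$,
\begin{equation}\label{eq:main}
\P\big(\cS(x_i,y_j)\le s_{ij}\text{ for all }i,j\big)=\Phi(s);
\end{equation}
\item (ii) (arbitrary thresholds) for $s\in\R^{n\times m}$, let $D_s$ be the polyhedron of arrays $\sigma$ such that $\sigma\le s'\le s$ entrywise for some $s'\in\cC$. The distributional derivative $\tau_s=\prod_c(-\partial_c)\mathbf 1_{D_s}$ has compact support, and
\begin{equation}\label{eq:inv}
\P\big(\cS(x_i,y_j)\le s_{ij}\text{ for all }i,j\big)=\langle\tau_s,\Phi\rangle;
\end{equation}
\item (iii) (two paths side by side) for $n=m=2$ and all real $a,b$,
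\begin{equation}\label{eq:two}
\P\big(\cS(x_1,y_2)\le a,\ \cS(x_2,y_1)\le b\big)=\int_{\R}\frac{\partial\Phi}{\partial s_{11}}\begin{pmatrix}\theta&a\\ b&a+b-\theta\end{pmatrix}d\theta.
\end{equation}
Integrating only over $\theta\le u$ adds the condition $\cS(x_1,y_1)\le u$ on the left.
\end{itemize}
\end{thm}

Any three points of the plane lie in a $3\times3$ grid. So the theorem gives every two-point and every three-point distribution of the Airy sheet.

\paragraph{Some remarks.} We comment on the scope of the result.

\begin{rem}
For $n=m=1$ the series is the Fredholm expansion of the Tracy--Widom distribution. For $n=1$ it describes the Airy process. Two-point series with cross terms of this kind were obtained by Nguyen--Zygouras~\cite{NZ17} and Dimitrov~\cite{Dim23}. The additive thresholds of~\cite{MQR21} form the subspace of dimension $n+m-1$ on which every inequality~\eqref{eq:sub} is an equality. The cone $\cC$ has full dimension $nm$.
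\end{rem}

\begin{rem}
No factor of $W$ couples two incomparable cells. Their dependence is carried entirely by the other cells, which is why~\eqref{eq:main} needs submodularity. Indeed, for $n=m=2$ and $s_{11},s_{22}\to\infty$, the series tends to a product of two Tracy--Widom distribution functions. But $\cS$ is continuous, so $\cS_{12}$ and $\cS_{21}$ are not independent when the points are close.
\end{rem}

\begin{rem}
By (i), the law of $(\cS_c)$ has the real-analytic density $(\prod_c\partial_c)\Phi$ on the interior of $\cC$. Part (ii) also recovers the mass on the boundary. In particular the theorem determines the law of $\cS_{12}+\cS_{21}-\cS_{11}-\cS_{22}$, an increment of the Airy difference profile studied in~\cite{BGH21}.
\end{rem}

\begin{rem}\label{rem:large}
We do not prove~\eqref{eq:main} for larger grids. Condition~\eqref{eq:tame} is used only to bound the terms of the series. The exact identity of Theorem~\ref{thm:lpp} below holds for all $n$ and $m$. For every grid, it expresses the left side of~\eqref{eq:main}, with $s$ in the interior of $\cC$, as a limit of explicit integrals over products of unitary groups.
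\end{rem}

\section{Last passage percolation and rank varieties}

Consider a Poisson process of unit intensity on $\R\times[0,T]$. Fix $a_n<\dots<a_1<b_1<\dots<b_m$ and put $I_{ij}=[a_i,b_j]$, so that $I_c\subset I_{c'}$ exactly when $c\le c'$. Let $L_c$ be the largest number of Poisson points on an up-right path in $I_c\times[0,T]$.

Let $I^\circ_c=I_c\setminus\bigcup_{c'<c}I_{c'}$. These sets are empty unless $i=1$ or $j=1$. The $n+m-1$ non-empty ones, called \emph{blocks}, partition $I_{nm}$. For $U=(u_1,\dots,u_r)$ on a positively oriented circle centered at $0$, write
\[
dU=\frac1{r!}\prod_{a\ne b}\Big(1-\frac{u_a}{u_b}\Big)\prod_a\frac{du_a}{2\pi\ii u_a}.
\]
This is the eigenvalue law of a rescaled Haar unitary matrix. For $c<c'$, the M\"obius function $\mu(c,c')$ equals $-1$ if $c'-c$ is $(1,0)$ or $(0,1)$, equals $1$ if $c'-c=(1,1)$, and vanishes otherwise.

\begin{thm}\label{thm:lpp}
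Let $n,m$ be arbitrary. Let $r=(r_c)$ be a submodular array of non-negative integers with $r_c\le r_{c'}$ for $c\le c'$, and put $P=\P(L_c\le r_c\text{ for all }c)$.
\begin{itemize}
\item (i) Let $U_c$ consist of $r_c$ variables on a circle of radius $R_c$, where $R_c>R_{c'}$ for $c<c'$. Then
\begin{equation}\label{eq:gessel}
P=e^{-T|I_{nm}|}\oint\exp\Big(\sum_{u\in U_{nm}}\frac Tu+\sum_c|I^\circ_c|\sum_{u\in U_c}u\Big)\prod_{c<c'}\prod_{\substack{u\in U_c\\u'\in U_{c'}}}\Big(1-\frac{u'}u\Big)^{\mu(c,c')}\prod_cdU_c.
\end{equation}
\item (ii) As a power series in $T$, the probability $P$ equals the series~\eqref{eq:Phi} with
\begin{equation}\label{eq:Gdisc}
G_c(u)=u^{-r_c}\exp\big(|I_c|u-T/u\big).
\end{equation}
The contours are now positively oriented circles around $0$, with $|z^c_a|>|w^c_b|$, and with $|w^c_a|>|z^{c'}_b|$ for $c<c'$. Finitely many $k$ contribute to each power of $T$.
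\end{itemize}
\end{thm}

For $n=m=1$, part (i) is Gessel's identity~\cite{Ges90} and part (ii) is the Borodin--Okounkov formula~\cite{BOk00}.

The proof uses geometry that is known in other contexts. The link between longest chains and ranks of matrices goes back to Sturmfels~\cite{Stu90}. It was extended to Schubert varieties in~\cite{KM05,WY12}, and related pipe dream models were studied probabilistically in~\cite{MPPY24}. Rank conditions on intervals of columns appear in~\cite{Knu14}. Resolutions by grids of subspaces are variants of the Bott--Samelson construction~\cite{Mag98,Cib20}.

\paragraph{Notation.} An \emph{alphabet} $A$ is a specialization of the algebra of symmetric functions, given by its power sums $p_l(A)$. Alphabets are added and subtracted by adding and subtracting power sums. A finite set $Y$ of variables is an alphabet, and $Y^{-1}$ is the set of their inverses. The Cauchy identity reads
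\[
H(A;B):=\exp\sum_{l\ge1}\frac{p_l(A)p_l(B)}l=\sum_\lambda s_\lambda(A)s_\lambda(B).
\]
For finite sets, $H(A-A';B)$ is the rational function $\prod_{b\in B}\big[\prod_{a'\in A'}(1-a'b)\big/\prod_{a\in A}(1-ab)\big]$.

We first work with $M\times K$ matrices. Take column intervals $J_{ij}=[e_i,f_j]$ with $1=e_n<\dots<e_1\le f_1<\dots<f_m=K$, and define the blocks $J_c^\circ$ as above. Assume that $M$ and the sizes of all blocks are at least $r_{nm}$. Give the rows the weights $\eta=\{\eta_1,\dots,\eta_M\}$ and the columns the weights $\xi_1,\dots,\xi_K$. Let $\Xi_c$ and $\Xi_c^\circ$ be the sets of weights of the columns in $J_c$ and $J_c^\circ$.

A \emph{chain} is a set of positions that increases strictly in both row and column. Define
\[
\cG=\sum_{(d_{hl})}\ \prod_{h,l}(\eta_h\xi_l)^{d_{hl}}.
\]
The sum is over non-negative integer matrices whose support contains, for each $c$, no chain of size $r_c+1$ in the columns $J_c$.

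Given alphabets $(Y_c)$, set $Y_{ij}=\eta$ when $i=n+1$ or $j=m+1$, and put
\[
Y^+_{ij}=Y_{i+1,j}+Y_{i,j+1}-Y_{i+1,j+1}.
\]

\begin{prop}\label{prop:loc}
For $r$ as in Theorem~\ref{thm:lpp}, we have, as power series in the $\xi_l$,
\begin{equation}\label{eq:loc}
\cG=\sum_{(Y_c)}\ \prod_cH(\Xi^\circ_c;Y_c)\,H(Y_c^+-Y_c;Y_c^{-1}).
\end{equation}
The sum is over subsets $Y_c\subset\eta$ with $|Y_c|=r_c$ and $Y_c\subset Y_{c'}$ for $c\le c'$.
\end{prop}

\begin{proof}
Let $\cX$ be the set of complex $M\times K$ matrices $X$ such that $\rk X_{J_c}\le r_c$ for all $c$. Here $X_J$ is the submatrix formed by the columns in $J$. Give the coordinate $X_{hl}$ the weight $\eta_h\xi_l$.

\emph{Step 1: $\cG$ is the Hilbert series of $\cX$.} Consider any sum of ideals, each generated by all minors of one size in one interval of columns of a generic matrix. By a theorem of Seccia~\cite{Sec22}, together with~\cite{Stu90}, these minors form a Gr\"obner basis of the sum for a term order that selects main diagonals. (The case we need is also contained in~\cite{WY12}, through the embedding of Step~3.)

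Apply this to the minors of size $r_c+1$ of the $X_{J_c}$. The initial ideal is generated by the monomials of the forbidden chains. These are squarefree, so the ideal of minors is radical and is the ideal of $\cX$. The monomials outside the initial ideal form a basis of $\C[\cX]$, and $\cG$ enumerates them.

\emph{Step 2: all bounds are attained by one matrix $X_0$.} For $i,j\ge2$ put
\[
\Delta_{ij}=r_{i-1,j}+r_{i,j-1}-r_{i,j}-r_{i-1,j-1}\ge0.
\]
Place distinct standard basis vectors as columns of $X_0$, as follows:
\begin{itemize}
\item $r_{11}$ vectors in $J^\circ_{11}$;
\item for each $i\ge2$, $r_{i,m}-r_{i-1,m}$ vectors in $J^\circ_{i1}$;
\item for each $j\ge2$, $r_{n,j}-r_{n,j-1}$ vectors in $J^\circ_{1j}$;
\item for all $i,j\ge2$, $\Delta_{ij}$ vectors, each placed in both $J^\circ_{i1}$ and $J^\circ_{1j}$.
\end{itemize}
The remaining columns are zero. The number of these vectors that do not occur in $J_{ij}$ is
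\[
(r_{nm}-r_{im})+(r_{nm}-r_{nj})+\sum_{i'>i,\,j'>j}\Delta_{i'j'}=r_{nm}-r_{ij}.
\]
The case $(i,j)=(1,1)$ shows that $r_{nm}$ vectors are used in all, so there is room for them. Hence $\rk(X_0)_{J_c}=r_c$ for every $c$.

\emph{Step 3: $\cX$ is irreducible and normal, with rational singularities.} Put
\[
g(X)=\begin{pmatrix}X&1_M\\1_K&0\end{pmatrix}\in GL_{M+K}.
\]
The first $M+e_i-1$ rows and first $f_j$ columns of $g(X)$ have rank $e_i-1+\rk X_{J_{ij}}$. Let $\Sigma\subset GL_{M+K}$ be defined by bounding these $nm$ corner ranks by $e_i-1+r_{ij}$. Then $\cX=g^{-1}(\Sigma)$.

Cut the rows after each $M+e_i-1$ and the columns after each $f_j$. Invertible block lower triangular matrices acting on the left, and block upper triangular ones acting on the right, preserve the corner ranks. They bring $g(X_0)$ to a permutation matrix whose descents and inverse descents occur only at the cuts. The essential set of this permutation therefore lies among our $nm$ corners, and by Step~2 its ranks there are exactly our bounds.

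The rank conditions of a permutation at its essential set define the closure of its $B_-\times B_+$ orbit, where $B_\mp$ are the lower and upper triangular groups~\cite[\S3]{Ful92}. So $\Sigma$ is the preimage in $GL_{M+K}$ of a Schubert variety. It is therefore normal, with rational singularities~\cite[Ch.~3]{BK05}.

Next, the map $(b_-,X,b_+)\mapsto b_-g(X)b_+$ is a submersion. At $(1,0,1)$, variations of $b_\mp$ give the entries weakly below, or weakly to the right of, a $1$ of $g(0)$. The remaining entries are exactly those of the block $X$. The submersive locus is open and invariant under $B_-\times B_+$. It is also invariant under $X\mapsto tX$ for $t\neq0$, since this scaling of $g(X)$ is realized by diagonal matrices. So it is the whole space.

The preimage of $\Sigma$ under this map is $B_-\times\cX\times B_+$. Hence $\cX$ is normal, with rational singularities. It is a cone, so it is connected, and therefore irreducible.

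\emph{Step 4: a resolution.} Let $\cF$ be the variety of families of subspaces $V_c\subset\C^M$ with $\dim V_c=r_c$ and $V_c\subset V_{c'}$ for $c\le c'$. Set $V_{i,0}=0$, and $V_{ij}=\C^M$ for $i=n+1$ or $j=m+1$. Choose the subspaces for $i=n,\dots,1$ in turn, and for each $i$ in the order $j=1,\dots,m$. The only constraint at each stage is $V_{i,j-1}\subset V_{ij}\subset V_{i+1,j}$. So $\cF$ is a tower of Grassmannian bundles. It is smooth, projective and irreducible, and its cotangent bundle has the $K$-theory class
\begin{equation}\label{eq:cot}
\sum_{i,j}(V_{i+1,j}-V_{ij})^*\,(V_{ij}-V_{i,j-1})=\sum_{i,j}(V_{i+1,j}+V_{i,j+1}-V_{i+1,j+1}-V_{ij})^*\,V_{ij}.
\end{equation}

Let $Z$ be the total space of the bundle $\mathcal E=\bigoplus_c\operatorname{Hom}(\C^{J^\circ_c},V_c)$ on $\cF$. Its points are the pairs $((V_c),X)$ such that the columns of $X_{J_c}$ lie in $V_c$. The projection $Z\to\cX$ is proper. It is an isomorphism over the open set where all ranks equal $r_c$, because there $V_c$ must be the column span. That set is non-empty by Step~2 and dense by Step~3. So $Z\to\cX$ is a resolution of singularities.

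Since $\cX$ is affine with rational singularities, $H^0(Z,\mathcal O)=\C[\cX]$ and the higher cohomology vanishes. By Step~1, $\cG$ is then the equivariant Euler characteristic of $\operatorname{Sym}\mathcal E^*$ on $\cF$.

We compute it, in each degree, by the Atiyah--Bott formula~\cite{AB68}. This sums, over the torus fixed points, the character of the fiber divided by $\prod(1-t)$, with $t$ running over the cotangent weights. The fixed points are the families of coordinate subspaces. If $V_c^*$ has the set of weights $Y_c$, the fiber has character $\prod_cH(\Xi_c^\circ;Y_c)$. By~\eqref{eq:cot}, the cotangent weights contribute $\prod_cH(Y_c^+-Y_c;Y_c^{-1})$. This proves~\eqref{eq:loc}.
\end{proof}

To evaluate~\eqref{eq:loc} we need three descriptions of one operator. Let $\Pi_r$ be the linear map on symmetric functions that fixes $s_\lambda$ if $\lambda$ has at most $r$ parts, and kills it otherwise.

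\begin{prop}\label{prop:Pi}
Let $f$ be a symmetric function.
\begin{itemize}
\item (a) With $U$ consisting of $r$ variables, $(\Pi_rf)(A)=\oint f(U)H(A;U^{-1})\,dU$.
\item (b) If $A=A_1-A_2$ for disjoint finite sets of variables with $|A_1|-|A_2|\ge r$, then
\[
(\Pi_rf)(A)=\sum_{Y\subset A_1,\ |Y|=r}f(Y)\,H(A-Y;Y^{-1}).
\]
\item (c) We have $\Pi_r=\sum_{k\ge0}\Pi_{r,k}$, where $\Pi_{r,k}$ preserves degree, vanishes in degrees below $k$, and is given by
\[
(\Pi_{r,k}f)(A)=\frac{(-1)^k}{(k!)^2}\oint_{|w|<|z|}H(A;\alpha)\,f(A+\beta)\,\det\Big[\frac1{z_a-w_b}\Big]^2\prod_{a=1}^k\Big(\frac{w_a}{z_a}\Big)^r\frac{dz_a\,dw_a}{(2\pi\ii)^2}.
\]
Here $p_l(\alpha)=(-1)^{l-1}\sum_a(w_a^{-l}-z_a^{-l})$ and $p_l(\beta)=(-1)^{l-1}\sum_a(z_a^l-w_a^l)$.
\end{itemize}
\end{prop}

\begin{proof}
Part (a) follows from the Cauchy identity and the orthonormality of Schur polynomials under $dU$.

For (b), use (a) on a circle enclosing $A_1$. In each variable $u$, the density of $dU$ has a pole of order at most $r$ at $0$. The factor $H(A;u^{-1})$ vanishes there to order $|A_1|-|A_2|\ge r$. So the only poles are the simple ones at the points of $A_1$. The Vandermonde factor forces the $r$ variables to take distinct values, and the residues give the stated sum.

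For (c) we use Okounkov's theorem~\cite{Oko01}. Under the Schur measure $s_\lambda(B)s_\lambda(A)/H(B;A)$, the set $\{\lambda'_i-i+1\}_{i\ge1}$ is determinantal, where $\lambda'$ is the conjugate partition. Its kernel is
\[
K(p,q)=\oint_{|w|<|z|}\frac{F(z)}{F(w)}\,\frac{z^{-p}w^{q-1}}{z-w}\,\frac{dz\,dw}{(2\pi\ii)^2},\qquad F(u)=\frac{\sum_le_l(B)u^l}{\sum_le_l(A)u^{-l}},
\]
where the $e_l$ here are the elementary symmetric functions. This holds as an identity of formal series.

Let $N_r(\lambda)$ be the number of points larger than $r$, and define $\Pi_{r,k}s_\lambda=(-1)^k\binom{N_r(\lambda)}ks_\lambda$. These operators sum to $\Pi_r$, and they vanish in degrees below $k$. The mean of $\binom{N_r}k$ is $\frac1{k!}\sum_{p_1,\dots,p_k>r}\det[K(p_a,p_b)]$. Summing the geometric series turns this into
\[
\frac1{k!}\oint\det\Big[\frac1{z_a-w_b}\Big]\prod_a\frac{F(z_a)}{F(w_a)}\,\frac{(w_a/z_a)^r}{z_a-w_a}\,\frac{dz_a\,dw_a}{(2\pi\ii)^2}.
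\]
Symmetrizing in the $w_a$ produces the second determinant and another factor $1/k!$. Also $\prod_aF(z_a)/F(w_a)=H(B;\beta)H(A;\alpha)$. Multiplying by $(-1)^kH(B;A)$ gives (c) for $f=H(B;\,\cdot\,)$. The coefficient of $s_\lambda(B)$ gives it for $f=s_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lpp}]
Regard the $Y_c$ for the moment as independent alphabets. Let $\Theta_c$ be the operator that applies $\Pi_{r_c}$ in the alphabet $Y_c$ and then substitutes $Y_c^+$ for $Y_c$. List the cells as $c_1,\dots,c_{nm}$, so that each cell comes after all smaller ones. We claim that
\begin{equation}\label{eq:iter}
\cG=\Theta_{c_{nm}}\cdots\Theta_{c_1}\prod_cH(\Xi^\circ_c;Y_c).
\end{equation}

To see this, perform the sums in~\eqref{eq:loc} in the same order. Suppose we have reached $c=(i,j)$, with the subsets at later cells fixed. In each degree in $\xi$, the summand depends on $Y_c$ only through a symmetric function of $Y_c$ times $H(Y_c^+-Y_c;Y_c^{-1})$. The set $Y_c$ ranges over the $r_c$-subsets of $A_1=Y_{i+1,j}\cap Y_{i,j+1}$, and
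\[
Y_c^+=A_1-A_2,\qquad A_2=Y_{i+1,j+1}\setminus(Y_{i+1,j}\cup Y_{i,j+1}).
\]
For $i<n$ and $j<m$, submodularity gives
\[
|A_1|-|A_2|=r_{i+1,j}+r_{i,j+1}-r_{i+1,j+1}\ge r_{ij}.
\]
For $i=n$ or $j=m$, the inequality $|A_1|-|A_2|\ge r_{ij}$ follows from monotonicity and $M\ge r_{nm}$. So Proposition~\ref{prop:Pi}(b) applies, and the sum over $Y_c$ acts as $\Theta_c$. This proves~\eqref{eq:iter}.

Each $\Theta_c$ preserves total degree, so~\eqref{eq:iter} is a finite computation in each degree. Rewriting every $\Theta_c$ with Proposition~\ref{prop:Pi}(a) gives
\begin{equation}\label{eq:G1}
\cG=\oint H(\eta;U_{nm}^{-1})\prod_cH(\Xi_c^\circ;U_c)\prod_{c<c'}H(U_{c'};U_c^{-1})^{-\mu(c,c')}\prod_cdU_c.
\end{equation}

Alternatively, use Proposition~\ref{prop:Pi}(c), with alphabets $\alpha_c,\beta_c$ built from $z^c,w^c$. Under the integral, $\Theta_c$ replaces $Y_c$ by $Y_c^++\beta_c$ and multiplies by $H(Y_c^+;\alpha_c)$. By inclusion--exclusion, the recursion $Y_c=Y_c^++\beta_c$ has the solution
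\[
Y_c=\eta+\sum_{c'\ge c}\beta_{c'},\qquad Y_c^+=\eta+\sum_{c'>c}\beta_{c'}.
\]
Since $\Xi_c=\sum_{c'\le c}\Xi^\circ_{c'}$, the product of all the $H$-factors becomes
\begin{equation}\label{eq:G2}
H(\Xi_{nm};\eta)\ \prod_cH(\Xi_c;\beta_c)H(\eta;\alpha_c)\ \prod_{c<c'}H(\alpha_c;\beta_{c'}).
\end{equation}
Summing the logarithmic series shows that $H(\alpha_c;\beta_{c'})$ is the factor attached to $c<c'$ in~\eqref{eq:W}.

In both~\eqref{eq:G1} and~\eqref{eq:G2}, the factor for $c<c'$ arises as a power series in ratios of a variable of $c'$ to a variable of $c$. These series converge absolutely on the stated circles, so they may be summed under the integral.

It remains to pass to the Poisson model. Fix a degree $d$, and take $M$ and all block sizes to be at least $\max(d,r_{nm})$. The specialization $p_1=t$, $p_2=p_3=\dots=0$ sends a homogeneous symmetric function of degree $h$ to $t^h/h!$ times its coefficient of a product of $h$ distinct variables. Apply it to $\eta$ with $t=T$, and to each $\Xi_c^\circ$ with $t=|I_c^\circ|$. The part of $\cG$ of degree $d$ becomes
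\[
\sum_{\sum_cd_c=d}\ \prod_c\frac{(T|I_c^\circ|)^{d_c}}{d_c!}\cdot\frac{\mathcal N((d_c))}{d!}.
\]
Here $\mathcal N((d_c))$ counts the $d\times d$ permutation matrices, with column blocks of sizes $d_c$, that satisfy the chain constraints. This expression is $e^{T|I_{nm}|}$ times the probability that $I_{nm}\times[0,T]$ contains $d$ points and $L_c\le r_c$ for all $c$.

Under the same specialization, \eqref{eq:G1} gives (i), since both sides of~\eqref{eq:gessel} are entire in $T$. In~\eqref{eq:G2}, the first factor becomes $e^{T|I_{nm}|}$. The factors of the cell $c$, together with $\prod_a(w^c_a/z^c_a)^{r_c}$, become $\prod_aG_c(z_a^c)/G_c(w_a^c)$. Terms with some $k_c>d$ do not contribute up to degree $d$. This gives (ii).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Bounding the cross factors of $W$ one at a time costs $e^{C|k|^2}$, which the factorials cannot absorb. A similar difficulty is discussed in~\cite{NZ17,Dim23}. We instead read $\log|W|$ as an electrostatic energy and use Onsager's device of smearing the charges~\cite{Ons39}.

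\begin{prop}\label{prop:bound}
Assume~\eqref{eq:tame} and let $\varrho>0$. Suppose that $|z^c_a-w^c_b|\ge2\varrho$ for all $c,a,b$, and that variables of distinct comparable cells are at distance at least $2\varrho$. Then $|W|\le\varrho^{-2|k|}$.
\end{prop}

\begin{proof}
Let $Q_{cc'}$ equal $2$ if $c=c'$, equal $1$ if $c,c'$ are distinct and comparable, and equal $0$ otherwise. We first show that $Q$ is positive semidefinite. We have $Q=E_n\otimes E_m+(E_n\otimes E_m)^{\mathsf T}$, where $E_n=(\mathbf 1_{i\le i'})_{i,i'=1}^n$.

As $\zeta$ runs over the $(n+1)$-th roots of unity other than $1$, the vectors $\phi_\zeta=(\zeta^i)_{i=1}^n$ form a basis of $\C^n$. They satisfy
\[
\phi_\zeta^*E_n\phi_\omega=\sum_{i=1}^n\zeta^{-i}\,\frac{\omega^i-1}{1-\omega}=\frac{n+1}{1-\omega}\,\mathbf 1_{\zeta=\omega}.
\]
For $\omega=e^{2\pi\ii p/(n+1)}$, the number $1/(1-\omega)$ has argument $\pi(\frac12-\frac p{n+1})$. So in the tensor product basis the sesquilinear form of $E_n\otimes E_m$ is diagonal, with entries of argument
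\[
\pi\Big(1-\frac p{n+1}-\frac q{m+1}\Big),\qquad1\le p\le n,\quad1\le q\le m.
\]
These all lie in $[-\pi/2,\pi/2]$ exactly when~\eqref{eq:tame} holds. Hence $Q\ge0$.

List all the variables as $u_1,\dots,u_{2|k|}$. Let $c(p)$ be the cell of $u_p$, and let $\sigma_p=1$ for a $z$-variable and $\sigma_p=-1$ for a $w$-variable. By the Cauchy determinant formula,
\[
\log|W|=\frac12\sum_{p\ne q}Q_{c(p)c(q)}\,\sigma_p\sigma_q\log|u_p-u_q|.
\]
Let $\nu_p$ be the uniform probability measure on the circle of radius $\varrho$ around $u_p$, and write $[\nu,\nu']=\iint\log|u-u'|\,d\nu\,d\nu'$. From $\int\log|u-u'|\,d\nu_p(u)=\log\max(|u_p-u'|,\varrho)$ we get
\[
[\nu_p,\nu_p]=\log\varrho,\qquad[\nu_p,\nu_q]\ge\log|u_p-u_q|,
\]
with equality when $|u_p-u_q|\ge2\varrho$. By hypothesis, equality holds for every pair that has a negative coefficient. Putting $\nu^c=\sum_{c(p)=c}\sigma_p\nu_p$, we obtain
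\[
\log|W|\le\frac12\sum_{c,c'}Q_{cc'}[\nu^c,\nu^{c'}]-2|k|\log\varrho.
\]
Each $\nu^c$ has total mass zero. The form $[\cdot,\cdot]$ is negative semidefinite on compactly supported signed measures of mass zero and finite energy~\cite[Lemma~I.1.8]{ST97}. Since $Q\ge0$, the double sum is at most $0$.
\end{proof}

\paragraph{Convergence of the series.} Put $z=-v_c+\delta+\ii\theta$ and $w=-v_c-\delta+\ii\theta'$. For $s$ in a compact subset of $\C^{n\times m}$,
\[
|G_c(z)/G_c(w)|\le C\exp\big(-\delta(\theta^2+\theta'^2)+C|\theta|+C|\theta'|\big).
\]
Proposition~\ref{prop:bound} applies on these lines with a fixed $\varrho$. So the $k$-th term of~\eqref{eq:Phi}, with absolute values inside the integral, is at most $C^{|k|}/\prod_c(k_c!)^2$. Hence $\Phi$ converges absolutely and is entire.

The same bound holds for the series of Theorem~\ref{thm:lpp}(ii) on any fixed admissible circles, locally uniformly in $T\in\C$. That series is therefore entire in $T$. So is $P$, and the two agree for every $T>0$.

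\paragraph{Part (i).} Let $N\to\infty$ and $\epsilon=N^{-1/3}$, and take
\[
T=N,\qquad a_i=2x_iN^{2/3},\qquad b_j=N+2y_jN^{2/3},\qquad\text{so that}\quad|I_c|=N(1+2\epsilon v_c).
\]
Dauvergne and Vir\'ag~\cite{DV21} proved that Poisson last passage percolation converges to the directed landscape. In particular, jointly in $c$,
\begin{equation}\label{eq:DV}
N^{-1/3}\big(L_c-2N-2v_cN^{2/3}\big)\to\cS_c\quad\text{in distribution.}
\end{equation}

Suppose first that all inequalities~\eqref{eq:sub} are strict, and set
\[
r_c=\lfloor2N+2v_cN^{2/3}+s_cN^{1/3}\rfloor.
\]
The array $(v_c)$ is strictly increasing and satisfies~\eqref{eq:sub} with equality. So $r$ meets the hypotheses of Theorem~\ref{thm:lpp} for large $N$. The laws of the $\cS_c$ have no atoms, so by~\eqref{eq:DV} the probability $P$ converges to the left side of~\eqref{eq:main}.

For the right side, let $\gamma_c=-(2\epsilon)^{-1}\log(1+2\epsilon v_c)$, which tends to $-v_c$. Use the circles
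\[
z^c_a=e^{\epsilon(\gamma_c+\delta+\ii\theta)},\qquad w^c_a=e^{\epsilon(\gamma_c-\delta+\ii\theta')},\qquad|\theta|,|\theta'|\le\pi/\epsilon.
\]
For large $N$ they are nested as required, and Proposition~\ref{prop:bound} applies with $\varrho$ a fixed multiple of $\epsilon$. Thus $\epsilon^{2|k|}|W|\le C^{|k|}$. The change of variables supplies exactly the factor $\epsilon^{2|k|}$, together with $\prod z^c_aw^c_a$.

Since $e^{\epsilon\gamma_c}=\sqrt{N/|I_c|}$, the function~\eqref{eq:Gdisc} satisfies
\[
\log\left|\frac{G_c(z)}{G_c(w)}\right|=2\sqrt{N|I_c|}\,\sinh(\epsilon\delta)\,\big(\cos\epsilon\theta+\cos\epsilon\theta'\big)-2\epsilon\delta r_c.
\]
At $\theta=\theta'=0$ this is $O(1)$, because $2\sqrt{N|I_c|}-r_c=O(\epsilon^{-1})$ and $N\epsilon^3=1$. Using $1-\cos t\ge2t^2/\pi^2$ on $[-\pi,\pi]$, we get for large $N$
\[
|G_c(z)/G_c(w)|\le C\exp\big(-2\delta(\theta^2+\theta'^2)/\pi^2\big).
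\]
So the integrands have a bound, independent of $N$, that is integrable and summable over $k$ against $1/\prod_c(k_c!)^2$.

It remains to take pointwise limits. Locally uniformly in $u$,
\begin{align*}
\log\frac{G_c(e^{\epsilon u})}{G_c(1)}&=2N(\sinh\epsilon u-\epsilon u)+2v_cN^{2/3}(e^{\epsilon u}-1-\epsilon u)-s_cu+O(\epsilon)\\
&\to\frac{u^3}3+v_cu^2-s_cu.
\end{align*}
The function $W$ is translation invariant and homogeneous of degree $-2|k|$. So $\epsilon^{2|k|}W$, evaluated at the points $e^{\epsilon u}$, tends to $W$ evaluated at the points $u$. Dominated convergence gives $P\to\Phi(s)$. This proves~\eqref{eq:main} in the interior of $\cC$.

For general $s\in\cC$, apply this to the strictly submodular array $s_{ij}+h(nm+1-ij)$ and let $h\downarrow0$. Distribution functions are right-continuous and $\Phi$ is continuous, so (i) follows.

\paragraph{Part (ii).} Write $D=D_s$ and $\cS=(\cS_c)$. The set $D$ is a non-empty closed polyhedron. It is bounded above by $s$ and is stable under decreasing any entry. Since $\cS\in\cC$ almost surely, the events $\{\cS\le s\}$ and $\{\cS\in D\}$ agree almost surely.

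Call $\sigma\in D$ \emph{maximal} if no entry can be increased without leaving $D$. By the definition of $D$, maximal points lie in $\cC$. If $\sigma\in D$ is not maximal, some entry $\sigma_c$ can be moved in both directions inside $D$. Then no defining inequality of $D$ that is tight at $\sigma$ involves this entry, so $\partial_c\mathbf 1_D=0$ near $\sigma$. Hence $\tau_s$ is supported on the maximal points.

Maximality depends only on which inequalities are tight, and it persists when more of them become tight. So the maximal points form a finite union of closed faces. An unbounded face would contain a ray whose direction has non-positive entries, and the points along such a ray are not maximal. Therefore $\tau_s$ has compact support contained in $\cC$.

For $h>0$ choose a smooth probability density $\varphi_h$ supported in $\cC\cap[0,h]^{n\times m}$, a set with non-empty interior. The function $\psi_h=\mathbf 1_D*\varphi_h$ equals $1$ on $D$, and it tends pointwise to $\mathbf 1_D$ as $h\to0$. It vanishes when any entry is large, so integrating once in each entry gives
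\[
\psi_h(\sigma)=\int\mathbf 1_{\sigma\le s'}\,(\tau_s*\varphi_h)(s')\,ds'.
\]
The smooth function $\tau_s*\varphi_h$ has compact support in $\cC+\cC=\cC$. So part (i) gives
\[
\E\,\psi_h(\cS)=\int\Phi(s')\,(\tau_s*\varphi_h)(s')\,ds'.
\]
Since $\Phi$ is smooth, letting $h\to0$ proves~\eqref{eq:inv}.

\paragraph{Part (iii).} Let $A_a=\{\cS_{12}\le a,\ \cS_{21}\le b\}$. For $h>0$ both arrays below are submodular, so by (i)
\[
\Phi\begin{pmatrix}\theta&a\\ b&a+b-\theta\end{pmatrix}-\Phi\begin{pmatrix}\theta-h&a\\ b&a+b-\theta\end{pmatrix}=\P\big(A_a,\ \theta-h<\cS_{11}\le\theta,\ \cS_{22}\le a+b-\theta\big).
\]
The right side is at most $\P(A_a,\ \theta-h<\cS_{11}\le\theta)$. It is at least $\P(A_{a-h},\ \theta-h<\cS_{11}\le\theta)$, because on that event
\[
\cS_{22}\le\cS_{12}+\cS_{21}-\cS_{11}<a+b-\theta.
\]
Divide $(u',u]$ into intervals of length $h$, sum over their right endpoints $\theta$, and let $h\to0$. Since $\cS_{12}$ has no atoms, both bounds tend to $\P(A_a,\ u'<\cS_{11}\le u)$. Since $\Phi$ is smooth, the sum of the left sides tends to the integral in~\eqref{eq:two} taken over $(u',u]$. In particular that integrand is non-negative. Letting $u'\to-\infty$ and then $u\to\infty$ completes the proof. \qed

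\section{Conclusion}

Joint distributions of last passage times that lie outside Schur processes can still be computed, provided the thresholds satisfy the same quadrangle inequality as the passage times. Such thresholds determine the law. In the scaling limit this gave the Airy sheet on every grid satisfying~\eqref{eq:tame}.

Three questions remain. The first concerns larger grids, where the form $Q$ is indefinite. Each term of Theorem~\ref{thm:lpp}(ii) still converges to the corresponding term of~\eqref{eq:Phi}, but we do not know whether the limiting series converges or how to resum it.

The second concerns differential equations. For the grids $1\times m$, $2\times2$, $2\times3$ and $2\times4$, the form $Q$ is that of the root lattice $A_m$, $D_4$, $E_6$ and $E_8$ respectively. This suggests that $\Phi$ is a tau function of the corresponding integrable hierarchy.

The third is to return to the cylinder. One would like analogous formulas for the model of~\cite{BO21} and for the periodic directed landscape~\cite{ACS26}, whose KPZ fixed point marginals were computed in~\cite{BLL26}.

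\end{document}
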